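\documentclass[a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
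\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fB}{\mathfrak B}
\newcommand{\bM}{\mathbf M}
\newcommand{\bH}{\mathbf H}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[Uniform non-vanishing of almost all central $L$-values]{Completed Modular Symbols and Uniform Non-vanishing of Almost All Central $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the newforms with trivial character whose weight and level are both at most $X$. We prove that $L(1/2,f)\neq0$ for almost all of those with root number $+1$, so that the non-vanishing proportion tends to the conjectured value $1/2$. For almost every level $N$, it suffices to average over weights slightly larger than the greatest prime factor of $N$. In particular, weights up to $N^{\varepsilon}$ suffice for a positive proportion of all levels. The results are unconditional.
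\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\cF(k,N)$ be the set of normalized newforms of even weight $k$ on $\Gamma_0(N)$, and let $\cF^+(k,N)$ be the subset with root number $+1$. For a growing union $\cF$ of sets $\cF(k,N)$, the non-vanishing problem asks for the best constant $c$ in
\begin{equation}\label{nvp}
\liminf\frac{\#\{f\in\cF:\ L(1/2,f)\neq0\}}{\#\cF}\geq c .
\end{equation}
When both root numbers are equally frequent, the functional equation gives $c\le1/2$. Equality is expected (cf. \cite{Bru95,ILS00}). Earlier results include the following.
\begin{itemize}
\item Iwaniec and Sarnak \cite{IS00} obtained $c=1/4$ for large prime level, and also for level one on average over the weight. Under the generalized Riemann hypothesis, Iwaniec, Luo and Sarnak \cite{ILS00} raised this to $9/32$.
\item For level one and a single weight divisible by $4$, where all root numbers are $+1$, Balkanova and Frolenkov \cite{BF21} obtained $1/5$. Xue \cite{Xue26} has recently obtained $1/3$ using modular forms modulo $2$; see also its sequel.
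\item With weight and prime level varying together, Wei, Yang and Zhao \cite{WYZ24} obtained $c=1/100$, over any totally real field. The uniform bound of \cite{ILS00}, under the generalized Riemann hypothesis, is $1/8$.
\end{itemize}
We take up the uniform problem of \cite{WYZ24} over $\Q$, and reach the optimal constant $c=1/2$ in families where weight and level both grow.

\subsection{Main Results}
Write $P^+(N)$ for the greatest prime factor of $N$, and $\psi(N)=[\mathrm{SL}_2(\Z):\Gamma_0(N)]$. The number of newforms of level $N$ and weight at most $K$ has order $\varphi(N)K^2$ \cite{GM05}. We measure the vanishing that is not forced by the root number through
\[
\beta(K,N):=\frac{1}{\psi(N)K^2}\sum_{k\le K}\#\{f\in\cF^+(k,N):\ L(1/2,f)=0\}.
\]

\begin{thmx}\label{A}
Let $X$ be large. All but $O(X\exp(-(\log X)^{1/10}))$ of the integers $N\le X$ satisfy
\[
\beta(K,N)\ll\exp(-(\log X)^{1/10})\qquad\text{for every }\ K\ge P^+(N)\exp((\log X)^{4/5}).
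\]
\end{thmx}

\subsubsection{Uniform non-vanishing}
\begin{corx}\label{B}
We have the following.
\begin{itemize}
\item Uniformly for $K\ge X$, and in particular for $K=X$,
\begin{equation}\label{box}
\frac{\sum_{k\le K}\sum_{N\le X}\#\{f\in\cF(k,N):\ L(1/2,f)\ne0\}}{\sum_{k\le K}\sum_{N\le X}\#\cF(k,N)}=\frac12+O\big((\log X)^{-1/5}\big).
\end{equation}
\item Let $0<\alpha\le1$, and let $\rho$ be Dickman's function. There is a set of levels $N$ of natural density $\rho(1/\alpha)>0$ along which the proportion of $f\in\bigcup_{k\le N^\alpha}\cF(k,N)$ with $L(1/2,f)\neq0$ tends to $1/2$.
\end{itemize}
\end{corx}

\subsubsection{Individual levels}
If the weight is larger, no level has to be excluded.
\begin{thmx}\label{C}
There is an absolute constant $c_0>0$ for which the following hold.
\begin{enumerate}
\item For every $N\le\exp(c_0\sqrt{\log K})$, we have $\beta(K,N)\ll\exp(-c_0\sqrt{\log K})$.
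\item For primes $q$, we have $\beta(K,q)\to0$ as $K/q^2\to\infty$.
\end{enumerate}
\end{thmx}

The average over the weight is essential to the method, and the case of fixed weight and growing prime level remains open. Unlike mollification, the method gives no useful lower bound for the non-zero values.

\subsection{Strategy of the Proof}
The main step is an inequality that removes a prime $p\nmid M$ from the level:
\begin{equation}\label{intro}
\beta(K,Mp)\ll\beta(2A,M)+\frac1p+\frac{p\log A}{K}+\frac{p\,v_p(\tau)}{\psi(M)A^2K}.
\end{equation}
Here $\tau=\tau(A,M)$ is a positive integer of controlled size which \emph{does not depend on $p$}. The last term is therefore much smaller for most $p$ than it is in the worst case. This is why Theorem \ref{A} involves $P^+(N)$ and not $N$.

\subsubsection{The winding element}
The path $\{0,\infty\}$ gives an element of completed homology. If $L(1/2,f)=0$ and the root number is $+1$, a local multiplicity one statement shows that this element dies in the torus homology of the whole $p$-adic representation attached to $f$. Many such $f$ produce a large quotient of completed homology in which it dies. The Hecke span of the winding element in weights near $A$ then has large corank, or else its index is divisible by a high power of $p$. These alternatives give the first and last terms of \eqref{intro}.

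The relation of $\{0,\infty\}$ to Kato's Euler system is studied by Zhou \cite{Zho18} and Colmez--Wang \cite{CW21}. Our multiplicity one statement is an automorphic form of the local sign decomposition of Burungale, Kobayashi, Nakamura and Ota \cite{BKNO25}; we prove the version we need. The representation theory rests on the work of Pa\v sk\=unas \cite{Pas10,Pas13,Pas15}.

\subsubsection{Small levels}
To start the induction, we show that frequent vanishing persists after quadratic twisting. We then show that a large set of forms would have many vanishing twists in common, which the large sieve rules out.

Removing primes from the level by changing the coefficient prime is in the spirit of Khare--Wintenberger \cite{KW09}. Counting classical points of completed homology has a precedent in \cite{Fu24}, and a Hilbert--Samuel count in the Hecke algebra modulo $2$ appears in \cite{Xue26}.

\subsection{Outline of the Paper}
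In \S\ref{s2} we develop the local theory, and in \S\ref{s3} we derive three inequalities between lengths of modules. In \S\ref{s4} we study the winding element. In \S\ref{s5} we prove \eqref{intro}. We treat small levels in \S\ref{s6} and complete the proofs in \S\ref{s7}.

\subsection{Notation Guide}
Implied constants are absolute, as is $C$, whose value may change. Weights $k$ are even, and $\nu=k/2-1$. We write $\chi_D$ for the Kronecker symbol and $\lambda_f(n)$ for the Hecke eigenvalues, normalized so that $|\lambda_f(q)|\le2$ at primes.

In \S\S\ref{s2}--\ref{s5}, $p$ is a prime exceeding an absolute constant, $\F$ is a sufficiently large finite field of characteristic $p$, $\cO=W(\F)$ and $E=\cO[1/p]$. Put $G=\mathrm{PGL}_2(\Q_p)$ and $G_0=\mathrm{PGL}_2(\Z_p)$. Let $I$ be the upper Iwahori subgroup and $I_1$ its pro-$p$ radical. Identify the diagonal torus $T$ with $\Q_p^\times$ through $\diag(a,1)$, and put $T_0=\Z_p^\times$ and $H=\mu_{p-1}$. Reduction modulo $p$ gives an $\F$-valued character $\omega$ of $I$, and of $T$ with $\omega(p)=1$. Set
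\[
t=\mat p001,\quad n(b)=\mat1b01,\quad w=\mat0110,\quad \Pi=\mat01p0,\quad g_0=\mat11p1 .
\]
We realize $V_k=\Sym^{2\nu}\cO^2\otimes\det^{-\nu}$ on the polynomials in $z$ of degree at most $2\nu$, with $n(b)$ acting by $z\mapsto z-b$. The vector $z^\nu$ is fixed by $T$, and antidiagonal matrices multiply it by $(-1)^\nu$.

For $U\in\{G_0,I\}$, a compact right $\cO[[U]]$-module $\cX$, and a representation $\Theta$ of $U$ that is finite over $\cO$, put $\cX_U(\Theta)=\cX\otimes_{\cO[[U]]}\Theta$. This is the Pontryagin dual of $\Hom_U(\Theta,\cX^\vee)$. We omit the subscript for representations of $G_0$ and for the characters $\omega^i$ of $I$.

\section{The Local Theory}\label{s2}

\subsection{Generic Blocks}
Let $\mathfrak C$ be the category of Pontryagin duals of smooth, locally finite length representations of $G$ on torsion $\cO$-modules. It contains the duals of admissible representations, and it is the product of its blocks \cite[\S5]{Pas13}.

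Call $m\in\Z/(p-1)$ an \emph{exponent} of a block $\fB$ if $\omega^m$ occurs in $\pi^{I_1}$ for some irreducible $\pi\in\fB$. By the classification of blocks, the exponents of a block lie in a set of the form $\{\pm m,\pm(1-m)\}$. Call $\fB$ \emph{generic} if no exponent $m$ satisfies $2m\equiv i$ with $|i|\le10$.

Fix a generic block $\fB$. Either $\fB=\{\pi\}$ with $\pi$ supersingular, or $\fB=\{\pi,\pi'\}$ with $\pi=\Ind\delta$ and $\pi'=\Ind\delta^{-1}\omega$, induced from the upper Borel subgroup. Write $\pi^{I_1}=\omega^m\oplus\omega^{-m}$, where $\delta|_H=\omega^m$ in the second case. Let $P,P'$ be projective envelopes of $\pi^\vee,\pi'^\vee$. We use the following results of Pa\v sk\=unas.
\begin{itemize}
\item[(L1)] \cite[\S6.1, \S7, Corollaries 8.7 and 8.11]{Pas13}. The center $R$ of the block is a power series ring in three variables over $\cO$. We have $\mathrm{End}(P)=R$, and $P$ is flat over $R$. The representation $\kappa=(P/\fm_RP)^\vee$ is $\pi$ in the first case, and has length two with constituents $\pi,\pi'$ in the second. In the second case there is an exact sequence
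\[
0\to P'\xrightarrow{\ b\ }P\to(\Ind J_\delta)^\vee\to0,
\]
where $J_\delta$ is the injective envelope of $\delta$ among locally finite smooth representations of $T$. There is a symmetric sequence with a map $b':P\to P'$. Both $bb'$ and $b'b$ are multiplication by one element $\varrho\in R$. In the first case we put $\varrho=1$.
\item[(L2)] \cite[Corollary 5.3 and \S6.1]{Pas15}. The module $P$ is projective over $\cO[[G_0]]$. For a Serre weight $\sigma$, we have $P(\sigma)=0$ unless $\sigma$ lies in the $G_0$-socle of $\pi$. If it does, $P(\sigma)$ is a cyclic $R$-module and $R/\mathrm{Ann}\,P(\sigma)\simeq\F[[u]]$.
\item[(L3)] \cite[Theorem 1.2 and \S4]{Pas10}. Call a representation of $I$ a \emph{chain} if its restriction to the upper or the lower unipotent subgroup of $I$ is $C^\infty(\Z_p,\F)$. A supersingular $\pi$ is a sum of four chains, and $\pi/\pi^{I_1}$ is the direct sum of their quotients by their socles.
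\end{itemize}
Let $\fn$ be the augmentation ideal of $\F[[I_1]]$, and let $\fa=\mathrm{Ann}_RP(\omega^m)$.

\begin{lemma}\label{basic}
We have the following assertions.
\begin{enumerate}
\item Each of $\omega^{\pm m}$ occurs exactly once in $\kappa[\fn^3]$, and $\dim\kappa^{g_0}\le6$.
\item $P(\omega^{\pm m})\simeq R/\fa$, and $P(\omega^i)=0$ for $i\ne\pm m$.
\item One can write $R=R_0[[x]]$, with $R_0$ a power series ring in two variables over $\cO$, so that $\fa=(p,x,y)$ for some $y\in R_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The socle filtration of a chain under the unipotent subgroup is $I$-stable, with one-dimensional layers. Two consecutive layers form an extension given by an $H$-eigenvector in $\Hom(I_1,\F)$. This is a non-zero multiple of the upper right entry, or of the lower left entry divided by $p$. Hence consecutive characters differ by $\omega^{\pm1}$, and $g_0$ fixes only a line in the chain. With (L3), this settles the supersingular case.

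By the Bruhat decomposition, $\Ind\delta$ is a direct sum of two chains. The first is the space of functions on the lower unipotent subgroup of $I$, and its layers are $\omega^m,\omega^{m+1},\omega^{m+2},\dots$. The second has the inverse characters. So $\pi[\fn^3]$ and $\pi'[\fn^3]$ have exponents $\pm(m+i)$ and $\pm(1-m+i)$ with $0\le i\le2$. The claim follows from genericity.

(2) The two constituents of $\Ind_I^{G_0}\omega^i$ have $I_1$-invariants $\omega^{\pm i}$. By (L2), $P(\omega^i)$ vanishes for $i\neq\pm m$, while $P(\omega^m)$ is $\F[[u]]$ or an extension of two such modules. It is cyclic by (1) and Nakayama's lemma, and $\Pi$ identifies it with $P(\omega^{-m})$.

(3) By the proof of (2), $R/\fa$ is a one-dimensional Cohen--Macaulay $\F$-algebra of multiplicity at most $2$. Its embedding dimension is therefore at most $2$, so $\fa$ contains a coordinate $x$. The image of $\fa$ in the factorial ring $R_0/p$ is unmixed of height one, hence principal.
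\end{proof}

\subsection{Two Annihilators}
Let $G_0'$ be the kernel of $G_0\to\mathrm{PGL}_2(\F_p)$, and let $I'=\mat{1+p\Z_p}{p\Z_p}{p^2\Z_p}{1}$. For $U\in\{G_0,I\}$, let $\fc_U\subset R$ be the annihilator of the $U'$-coinvariants of $P/p$.

\begin{lemma}\label{ann}
We have $\fa^3\subset\fc_{G_0}$. There is $\zeta\in R$ with $\zeta^p\in\fc_I$ and $\fa^{75}\subset(\zeta)+\fc_I$.
\end{lemma}
\begin{proof}
Let $\cN$ be the module of $I'$-coinvariants of $P/p$. It is a module over $\F[I_1/I']=\F[e_+,e_-]/(e_+^p,e_-^p)$, where we choose $e_\pm$ to be $H$-eigenvectors with characters $\omega^{\pm1}$. By Lemma \ref{basic}(2), $\cN$ is generated over $R[e_+,e_-]$ by an $H$-eigenvector $v$ and by $v\Pi$.

By Lemma \ref{basic}(1), the $H$-eigenspace of $\cN/\cN\fn^3$ containing $v$ is generated by $v$ over $R$. (This use of $\fn^3$ comes from \cite{BHHMS23}.) Hence $ve_+e_-\equiv\zeta v\pmod{\cN\fn^3}$ for some $\zeta\in R$. Applying $\Pi$ gives the same relation for $v\Pi$, up to a non-zero scalar. Thus $\zeta\cN\subset\cN\fn^2$, and so $\zeta^p\cN=0$.

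It also follows that the $\fn$-adic graded module of $\cN/\zeta\cN$ is spanned over $R/\fa$ by the elements $ve_\pm^i$ and $v\Pi e_\pm^i$ with $0\le i<p$. At most five of these have the same character as $v$. So the eigenspace $\cN_v$ containing $v$ has five generators over $R$, and $\fa^5\cN_v\subset\zeta\cN_v$. The annihilator of $\cN_v$ is $\fc_I$. By the determinant trick, $r^{25}\in(\zeta)+\fc_I$ for each $r\in\fa$. Since $\fa$ has three generators, the second assertion follows.

The $G_0'$-coinvariants are $\cN/\cN e_-$. There the eigenspace of $v$ has at most three layers, each killed by $\fa$. This gives the first assertion.
\end{proof}

\subsection{Algebraic Representations}
Put $s=s(k)=\lfloor(k-1)/(p+1)\rfloor$. Let $\theta$ be the product of the $p+1$ linear forms over $\F_p$, taken up to scalars. Filter $V_k/p$ by the powers of $\theta$, as in \cite{AS86}. For $0\le i<s$, the $i$-th layer is induced from one of the characters $\omega^{\pm(\nu-i)}$ of $I$. The last piece is zero or a Serre weight with $I_1$-invariants $\omega^{\pm(\nu-s)}$.

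Call $k$ \emph{regular} for $\fB$ if neither $\nu$ nor $\nu-s$ is an exponent of $\fB$. Put
\[
d(k)=\#\{0\le i<s:\ \nu-i\equiv\pm m \pmod{p-1}\}.
\]

\begin{lemma}\label{alg}
Let $k$ be regular for $\fB$.
\begin{enumerate}
\item $P(V_k)$ is $\cO$-flat. Its reduction modulo $p$ is a direct sum of iterated extensions of copies of $R/\fa$, with at most $C$ copies in each summand and $d(k)$ in all.
\item $\varrho$ is invertible on $\cX_U(V_k)[1/p]$ for every finitely generated object $\cX$ of the block and both choices of $U$. Moreover, $p^e\varrho^{-1}$ preserves $P(V_k)$ for some $e\ll\log k$.
\item There is an absolute constant $C_0$ such that, for $A\ge C_0p$, we have $\sum d(k)\gg(A/p)^2$. Here the sum is over the regular $k\in(A,2A]$ with either prescribed parity of $k/2$.
\end{enumerate}
The same holds for $V_k\otimes(\tfrac{\det}{p})$, with all the exponents $\nu-i$ shifted by $(p-1)/2$.
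\end{lemma}
\begin{proof}
(1) Suppose $i+p\le s$ and $r:=2\nu-i(p+1)\equiv-1\pmod p$. By the Chinese remainder theorem, the layers $i,\dots,i+p-1$ together form a module induced from a twist of $\Sym^r/(l^p)$, where $l$ is a linear form fixed by $n(1)$. On this quotient, $n(1)-1$ raises the $l$-adic order $j$ by one, with coefficient $\pm(r-j)$. This coefficient is non-zero for $j\le p-2$. So the quotient is free over the unipotent subgroup, and the induced module is projective and injective over $\F[\mathrm{PGL}_2(\F_p)]$.

These groups of $p$ layers therefore split off from $V_k/p$. What remains has fewer than $p$ layers at each end, together with the last piece. Now apply the exact functor $P(\cdot)$ and Lemma \ref{basic}(2). The last piece contributes nothing, by regularity.

(2) We may assume that $\pi=\Ind\delta$. The cokernel of $b:P'(V_k)\to P(V_k)$ is dual to $\Hom_{T_0}(V_k/(n(1)-1),J_\delta)$. The group $H$ acts on $J_\delta$ by $\omega^m$, and on the free quotient of $V_k/(n(1)-1)$ by $\omega^{\pm\nu}\neq\omega^m$. The torsion of $V_k/(n(1)-1)$ has exponent at most $pk$, since Bernoulli polynomials invert the difference operator. So the cokernel has exponent at most $pk$. The same holds for $b'$.

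For $U=I$, the two Bruhat cells show in the same way that both cokernels are killed by a power of $p$. Hence $\varrho$ is surjective on the finite $R[1/p]$-module $\cX_U(V_k)[1/p]$, and so bijective. The bound for $e$ follows.

(3) In a window of $p-1$ consecutive values of $\nu$, each $i<\min s$ with $m+i$ of the prescribed parity gives one $\nu\equiv m+i$. Only $O(1)$ values of $\nu$ in the window are irregular, and each accounts for $O(1+s/p)$ values of $i$. So each of the $\gg A/p$ windows contributes $\gg A/p$.
\end{proof}

For a finitely generated object $\cX$ of the block, put $Q=\Hom(P,\cX)$, a finite $R$-module. Put $h(\cX)=\sum_i\dim\cX(\omega^i)$, and assume from now on that it is finite.

\begin{lemma}\label{morita}
There is a morphism $\cX\to Q\otimes_RP$ whose composites with the evaluation map $Q\otimes_RP\to\cX$ are both $\varrho^2$. Moreover, $\dim Q/\fa Q\le h(\cX)$.
\end{lemma}
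\begin{proof}
The functor $\Hom(P,\cdot)$ kills the kernel and cokernel of evaluation. They are therefore killed by $\varrho$, which gives the first assertion. In the supersingular case evaluation is an isomorphism, and $Q/\fa Q=\cX(\omega^m)$.

In the other case, define $Q'$ and $\fa'$ using $P'$. For regular $k$ with $d(k)>0$, the $\cO$-flat modules $P(V_k)$ and $P'(V_k)$ are isomorphic after inverting $p$. So they have the same support, and the prime ideals $\fa,\fa'$ coincide. Since $P'(\omega^m)=0$, we have $\varrho\in\fa$ and
\[
\cX(\omega^m)=Q/(\fa Q+Q'b'),\qquad\cX(\omega^{1-m})=Q'/(\fa Q'+Qb).
\]
Indeed, both sides are right exact in $\cX$ and agree on $P$ and $P'$. Hence $\cX(\omega^{1-m})\to Q/\fa Q\to\cX(\omega^m)\to0$ is exact.
\end{proof}

\subsection{Homology of the Torus}
Define $\Phi(\cX)=(\cX^{t=1})_{T_0}$. The element $w$ acts on it as an involution, with eigenspaces $\Phi(\cX)^\pm$. Every antidiagonal matrix acts in the same way.

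\begin{lemma}\label{Phi}
The functor $\Phi$ is exact on a generic block, and $\dim\Phi(\kappa^\vee)=2$.
\end{lemma}
\begin{proof}
Let $\gamma$ generate $1+p\Z_p$. By the snake lemma, exactness follows if $t-1$ is surjective on $\cX^H$ and $\gamma-1$ is injective on its kernel. These properties pass to extensions and to inverse limits of compact modules. So we may take $\cX=\pi^\vee$.

For a principal series, the two closed $T$-orbits on $\mathbb P^1(\Q_p)$ carry non-trivial characters of $H$. Thus $\cX^H$ is the space of $\F$-valued measures on $T/H$. Both properties are clear, and $\dim\Phi(\cX)=1$.

For supersingular $\pi$, we have $\pi^\vee=\varprojlim_\psi\mathbf D^\sharp$, where $\mathbf D$ is the $(\varphi,\Gamma)$-module of an absolutely irreducible two-dimensional Galois representation \cite[Theorem C]{Ber10}. Here $t$ acts by the shift and $T_0$ acts through $\Gamma$. The kernel and cokernel of $\psi-1$ are the same on $\mathbf D^\sharp$ as on $\mathbf D$ \cite[\S II.5]{Col10}. They are the Iwasawa cohomology groups $H^1_{\rm Iw}$ and $H^2_{\rm Iw}$ \cite[\S II.1]{CC99}. By irreducibility, $H^2_{\rm Iw}=0$ and $H^1_{\rm Iw}$ is free of rank two over $\F[[T_0]]$. This gives both properties, and $\dim\Phi(\cX)=2$.
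\end{proof}

\section{The Length Inequalities}\label{s3}
Keep $\cX$ and $Q$ as above, and put $\ell(j)=\len(Q/\fa^jQ)$.

\subsection{A Lower Bound from Large Weights}
Let $K\ge p$. Choose a non-zero $g_0$-fixed vector $v_k\in V_k$ for each $k\le K$. Let $\Theta\subset\bigoplus_{k\le K}V_k$ be the $\cO[U]$-module generated by $(v_k)_k$. It has finite index, since the $V_k[1/p]$ are irreducible and distinct.

\begin{prop}\label{lower}
There is an integer $j_0\asymp K/p$, depending only on $K$ and $p$, such that every finite free $\cO$-module quotient of $Q\otimes_RP_U(\Theta)$ has rank $\ll[G_0:U]\,\ell(j_0)/j_0$.
\end{prop}
\begin{proof}
Put $n=\lceil K/p\rceil$, and let $\mathcal J$ be the maximal ideal of $\cO[[U']]$. We first show that $\mathcal J^{Cn}\Theta\subset p^n\Theta$.

Use the coordinates $\mat10{c}1\diag(a,1)n(b)$ if $U=G_0$, and $\mat10{pc}1\diag(a,1)n(b)$ if $U=I$. A matrix coefficient $F$ of $\Theta$ is a polynomial of degree at most $K$ in each of $a^{\pm1},b,c$, and is integral for $a\in\Z_p^\times$ and $b,c\in\Z_p$. Lagrange interpolation at consecutive integers prime to $p$ introduces denominators of valuation $O(K/p)$. Hence $p^{Cn}F\in\cO\langle a^{\pm1},b,c\rangle$. Right translation by $U'$ preserves this ring and is trivial modulo $p$. So $\mathcal J^j$ maps $F$ into $p^{j-Cn}\cO\langle a^{\pm1},b,c\rangle$. Evaluating at the identity proves the claim.

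Since $\fc_UP\subset P\mathcal J$, the module $Z=Q\otimes_RP_U(\Theta)/p^n$ is killed by $\fc_U^{Cn}$. Also $P_U(\Theta)$ is a quotient of the $g_0$-coinvariants of $P$. By Lemma \ref{basic}(1), $Z$ is therefore a quotient of $Q^6$.

Now apply Lemma \ref{ann}, and put $j_0=75(C+1)n$. If $U=G_0$, then $\fa^{j_0}Z=0$. If $U=I$, the powers of $\zeta^n$ filter $Z$ by $Cp$ quotients of $Z/\zeta^nZ$, and this last module is killed by $\fa^{j_0}$. In both cases $\len Z\ll[G_0:U]\,\ell(j_0)$. A free quotient of rank $r$ forces $\len Z\ge nr$.
\end{proof}

\subsection{An Upper Bound from a Single Weight}
\begin{prop}\label{upper}
For regular $k$ and every $j\ge1$,
\[
d(k)\,\ell(j)\ll j^2\big(\len(\cX(V_k)/p^j)+d(k)h(\cX)\log k\big).
\]
The same holds for $V_k\otimes(\tfrac{\det}{p})$.
\end{prop}
It is important that $j$ may be much larger than $k$.
\begin{proof}
Put $d=d(k)$, $\cN=P(V_k)$ and $Q_1=Q/\fa^jQ$. By Lemmas \ref{basic}(3) and \ref{alg}(1), $\cN/p$ has a presentation matrix $y-B$ of size $d$ over $R_0/p$. Here $B$ is block diagonal, with strictly triangular blocks of size at most $C$. As $\cN$ is $\cO$-flat, the presentation lifts:
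\[
\cN=R_0^d/(y-B)R_0^d,\qquad B^C\equiv0\pmod p.
\]
Thus $y-B$ is nilpotent of index $O(j)$ on $Q_1^d$, with cokernel $Q_1\otimes_{R_0}\cN$. We also have $x^C\cN\subset p\cN$. So $x\otimes1-1\otimes x$ is nilpotent of index $O(j)$ on $Q_1\otimes_{R_0}\cN$, with cokernel $Q_1\otimes_R\cN$.

The length of a module with a nilpotent endomorphism is at most the index times the length of the cokernel. Hence
\[
d\,\ell(j)\ll j^2\len(Q\otimes_R\cN/p^j).
\]
By Lemma \ref{morita}, the kernel of $Q\otimes_R\cN/p^j\to\cX(V_k)/p^j$ is killed by $\varrho^2$. By Lemma \ref{alg}(2), it is killed by $p^{2e}$. The source has at most $d\,h(\cX)$ generators over $\cO$, so the kernel has length at most $2e\,d\,h(\cX)$.
\end{proof}

\subsection{A Gap Principle}
\begin{lemma}\label{gap}
Let $h\ge\max(1,h(\cX))$ be an integer, and let $i,j\geq1$. If $\ell(j)>h^2ij^2$, then $\ell(2i)\ge i^3/(6h)$.
\end{lemma}
\begin{proof}
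The module $Q$ has $h$ generators over the regular local ring $S=\cO[[x,y]]$, whose maximal ideal $\fm$ generates $\fa$. Suppose $\ell(2i)<i^3/(6h)$. Then the annihilator of $Q/\fm^{2i}Q$ has colength less than $i^3/6<\len(S/\fm^i)$. So it contains an element $r\notin\fm^i$.

By the determinant trick, $Q$ is killed by $\det(r-B)$ for a matrix $B$ of size $h$ with entries in $\fm^{2i}$. This determinant has the same $\fm$-adic order as $r^h$, which is less than $hi$. Hence $\ell(j)\le h\cdot hi\cdot j^2$.
\end{proof}

\section{The Winding Element}\label{s4}

\subsection{Completed Modular Symbols}
Let $\Delta$ be the group of divisors of degree zero on $\mathbb P^1(\Q)$, and let $\bH_k(N)=(\Delta\otimes\Sym^{k-2}\Z^2)_{\Gamma_0(N)}$. We use the standard facts on modular symbols in \cite{Mer94}.

Fix $M$ prime to $p$. Let $\widetilde\Gamma\subset G$ be the image of the matrices over $\Z[1/p]$ with determinant in $p^\Z$ and lower left entry divisible by $M$. Then $G=\widetilde\Gamma G_0$, and $\widetilde\Gamma\cap G_0$ is the image of $\Gamma_0(M)$. Define
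\[
\bM=\Hom_{\widetilde\Gamma}\big(\Delta,C^\infty(G,E/\cO)\big)^\vee=\Delta\otimes_{\Gamma_0(M)}\cO[[G_0]].
\]
It is topologically spanned by symbols $[\delta,g]$, with $[\gamma\delta,\gamma g]=[\delta,g]$ for $\gamma\in\widetilde\Gamma$, and $G$ acts by right multiplication. We have
\[
\bM_{G_0}(V_k)=\bH_k(M)\otimes\cO,\qquad\bM_I(V_k)=\bH_k(Mp)\otimes\cO.
\]
By Manin's theorem, $\bM$ has $\psi(M)$ generators over $\cO[[G_0]]$. So it is a finite sum of block components $\bM_\fB$ in $\mathfrak C$, and
\begin{equation}\label{size}
\dim\bM(\omega^i)\le(p+1)\psi(M),\qquad\sum_\fB h(\bM_\fB)\le p^2\psi(M).
\end{equation}

Left multiplication on both entries of $[\delta,g]$ defines the Hecke operators $T_n$ for $(n,Mp)=1$. It also defines involutions $\iota$ and $W$, attached to $\diag(-1,1)$ and $W_M=\mat0{-1}M0$, and the degeneracy and transfer maps between tame levels. All of these commute with $G$. They induce the classical maps on modular symbols, with $T_n$ divided by $n^\nu$.

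Let $(N,U)$ be $(M,G_0)$ or $(Mp,I)$, and let $f\in\cF(k,N)$. Up to scaling, there is a unique $\iota$-invariant functional $\phi_f$ on $\bH_k(N)$ with the Hecke eigenvalues of $f$ away from $Mp$. We take its values in a finite extension $E_f$ of $E$. By uniqueness, $\phi_f$ is supported on one block, which we call the block of $f$. The center of that block acts on $\phi_f$ through a character.

Call $f$ \emph{good at $p$} if its block is generic and $k$ is regular for it.

\begin{lemma}\label{good}
The number of newforms of level $N$ and weight at most $K$ that are not good at $p$ is $O(\psi(N)K^2(p^{-1}+pK^{-1}))$.
\end{lemma}
\begin{proof}
Fix $k$, and let $\cX$ be the sum of the $\bM_\fB$ for which $\fB$ is not generic or $k$ is not regular. The exponents of these blocks lie in $O(1)$ classes. The number of forms in question is at most $\dim\cX_U(V_k/p)$.

For $U=I$, only $O(1+k/p)$ characters in $V_k/p$ lie in these classes. For $U=G_0$, only $O(1+k/p^2)$ pieces of the $\theta$-filtration do. Each contributes $O(p\psi(M))$ by \eqref{size}. Now sum over $k$.
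\end{proof}

Let $f$ be good at $p$, and put $P_f=P\otimes_RE_f$. By Lemma \ref{alg}(2), $\varrho$ has non-zero image in $E_f$. So Lemma \ref{morita} gives
\[
\bM_\fB\otimes_RE_f=(\Hom(P,\bM)\otimes_RE_f)\otimes_{E_f}P_f,
\]
with the tame operators acting on the first factor. By its uniqueness, $\phi_f$ is a pure tensor $\mu_f\otimes\phi_f'$, the eigenfunctional $\mu_f$ is unique up to scaling, and $(P_f)_U(V_k)$ is a line. We obtain a $G$-equivariant map
\[
\pr_f=\mu_f\otimes1:\ \bM\to P_f .
\]
It is $\iota$-invariant, it is an eigenvector for the $T_n$, and $\pr_f\circ W=\epsilon_f\pr_f$ for a sign $\epsilon_f$. Since $f$ is new, $\pr_f$ kills the transfers from smaller tame levels.

\subsection{Vanishing in the Homology of the Torus}
For a primitive even character $\chi$ of conductor $r$ prime to $Mp$, put
\[
e_\chi=\sum_{a\bmod r}\overline\chi(a)\,[\{a/r,\infty\},n(a/r)],
\]
extending scalars if necessary. Since $t$ and $n(\Z[1/p])$ lie in $\widetilde\Gamma$, we have $e_\chi t=e_\chi$ when $\chi(p)=1$. By Birch's formula, $\phi_f(e_\chi\otimes z^\nu)$ vanishes if and only if $L(1/2,f\otimes\chi)$ does.

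Let $D$ be $1$ or a prime congruent to $1$ modulo $8Mp$, and write $e_D=e_{\chi_D}$. If $abM\equiv-1\pmod D$, then $W_Mn(a/D)\in\Gamma_0(M)\,n(b/D)\mat0{-1}{MD^2}0$ in $\mathrm{PGL}_2(\Q)$. The last matrix reverses $\{0,\infty\}$, and $\chi_D(-M)=1$. Hence
\begin{equation}\label{We}
We_D=-e_Dw\quad\text{in }\Phi(\bM).
\end{equation}

\begin{prop}\label{key}
Let $f\in\cF^+(k,N)$ be good at $p$, and suppose that $L(1/2,f\otimes\chi_D)=0$. Then $\pr_f(e_D)=0$ in $\Phi(P_f)$.
\end{prop}
\begin{proof}
For any good newform $f$, of either root number, the formula $\xi_f(\mu)=\phi_f'(\mu\otimes z^\nu)$ defines a functional on $\Phi(P_f)$.

\emph{Step 1: $\xi_f\ne0$.} Choose a cubic character $\chi_1$ of conductor prime to $Mp$ with $\chi_1(p)=1$. Then $f\otimes\chi_1$ is not self-dual. By Friedberg--Hoffstein \cite[Theorem A]{FH95}, such a form has a non-vanishing quadratic twist with prescribed local components at any finite set of places. Take these components trivial at infinity and at the primes dividing $Mp$. We get an even character $\chi$ with $\chi(p)=1$ and $L(1/2,f\otimes\chi)\neq0$. Then $\xi_f(\pr_fe_\chi)\ne0$.

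\emph{Step 2: the sign of $\xi_f$.} If $N=M$, then $w\in G_0$, so $\xi_f$ has $w$-eigenvalue $(-1)^\nu$. The Fricke eigenvalue of $f$ is $\epsilon_f$.

If $N=Mp$, the involution $\mu\otimes v\mapsto\mu\Pi^{-1}\otimes\Pi v$ acts on the line $(P_f)_I(V_k)$ by a sign $\epsilon_p$. So $\xi_f$ has $w$-eigenvalue $(-1)^\nu\epsilon_p$. The product of this involution with $W$ is the Fricke involution of level $Mp$, because $W_{Mp}=\diag(1,p)W_M\in T_0\Pi$. So the Fricke eigenvalue is $\epsilon_f\epsilon_p$.

The root number is $(-1)^{\nu+1}$ times the Fricke eigenvalue. In both cases, therefore, root number $+1$ means that $\xi_f$ has $w$-eigenvalue $-\epsilon_f$.

\emph{Step 3: both $\Phi(P_f)^\pm$ are lines.} By Lemma \ref{Phi} and the flatness of $P$, their dimensions are those of $\Phi(\kappa^\vee)^\pm$. They depend only on the block, and their sum is $2$. By Steps 1 and 2, it suffices to find good newforms in this block, of level dividing $M$, with $\nu$ of either parity.

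Let $\cX\neq0$ be the $\iota$-invariant part of $\bM_\fB$. We claim that $\mathrm{Tor}_1^{\cO[[G_0]]}(\cX,\sigma)=0$ for every Serre weight $\sigma$. If $\sigma$ is a character, this follows from (L2) on taking a projective resolution in the block. Otherwise, the group is a quotient of $H_1(\Gamma_0(M),\Delta\otimes\sigma)$, which is $\sigma^{\Gamma_0(M)}=0$ by Poincar\'e duality.

Thus $\cX$ is projective over $\cO[[G_0]]$. By the $\theta$-filtration and Lemma \ref{alg}(3), the rank of $\cX(V_k)$ is unbounded along regular $k$ with $\nu$ of either parity. The Eisenstein part has bounded rank, so a cuspidal eigenfunctional occurs. It is a combination of pullbacks of $\phi_g$ under degeneracy maps, for a newform $g$ of level dividing $M$. These maps commute with $G$, so $g$ lies in $\fB$.

\emph{Step 4.} By \eqref{We}, $\pr_f(e_D)$ lies in the line $\Phi(P_f)^{-\epsilon_f}$. By Steps 1 and 2, $\xi_f$ is injective on this line. By hypothesis, $\xi_f(\pr_fe_D)=0$.
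\end{proof}

\section{Removing a Prime from the Level}\label{s5}

\subsection{Heights}
Let $\cS$ be a finite set of integers $D\le Y$, each equal to $1$ or to a prime congruent to $1$ modulo $8M$. Put
\[
\cZ_\cS(k)=\{f\in\cF^+(k,M):\ L(1/2,f\otimes\chi_D)=0\ \text{for all }D\in\cS\},
\]
and let $e_{D,k}=\sum_{a\bmod D}\chi_D(a)\{a/D,\infty\}\otimes(Dz-a)^\nu\in\bH_k(M)$. The set $\cZ_\cS(k)$ is Galois stable. For $k\geq4$, let $\mathbf C_\cS(k)$ be the quotient of $\bH_k(M)$ by the following:
\begin{itemize}
\item the images of $1-\iota$ and of $M^\nu(W-(-1)^{k/2})$;
\item the transfers from the levels $M/q$, for primes $q\mid M$;
\item the elements $T_ne_{D,k}$ with $D\in\cS$, $n\le kM^4$ and $(n,M)=1$, where $T_n$ is the classical operator.
\end{itemize}
This group does not depend on $p$. Put $\tau_\cS(A,M)=\prod_{A<k\le2A}\#\mathbf C_\cS(k)_{\rm tors}$.

\begin{lemma}\label{height}
Every characteristic zero functional on $\mathbf C_\cS(k)$ is a linear combination of Eisenstein eigenfunctionals and of the $\phi_f$ with $f\in\cZ_\cS(k)$. Moreover,
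\begin{equation}\label{tau}
\log\tau_\cS(A,M)\ll\psi(M)A^3\log(AMY).
\end{equation}
\end{lemma}
\begin{proof}
By Sturm's bound at level $M^3$, the listed $T_n$ span the rational Hecke algebra away from $M$. So the space of functionals is Hecke stable, and it splits into Eisenstein and cuspidal eigenspaces. The first two families of relations leave only the $\phi_f$ with $f\in\cF^+(k,M)$ in the cuspidal part. The third forces $f\in\cZ_\cS(k)$.

The group $\bH_k(M)$ is generated by $g=(k-1)\psi(M)$ Manin symbols. By the continued fraction algorithm, the Manin relations and the relations above have coefficients at most $(kMY)^{Ck}$ in these generators. The order of the torsion subgroup divides any non-zero minor of maximal size. Hadamard's inequality bounds its logarithm by $O(gk\log(kMY))$.
\end{proof}

\subsection{The Comparison in Each Block}
Assume now that the primes in $\cS$ are $1$ modulo $8Mp$. Fix a sign $\epsilon$, and let $K\ge p$ and $A\ge C_0p$. For each generic block $\fB$, let $\cT_\fB$ be a set of good newforms $f$ in $\fB$, of level $N$, weight at most $K$ and root number $+1$. Suppose that they all have $\epsilon_f=\epsilon$ and $L(1/2,f\otimes\chi_D)=0$ for every $D\in\cS$.

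Let $\cX_\fB$ be the image of $\bM$ in $\bigoplus_{f\in\cT_\fB}P_f$, and let $\ell_\fB$ be its length function from \S\ref{s3}.

\begin{prop}\label{transfer}
With $j_0\asymp K/p$ as in Proposition \ref{lower}, we have
\begin{equation}\label{T1}
\#\cT_\fB\ll[G_0:U]\,\ell_\fB(j_0)/j_0 .
\end{equation}
Let $z_\fB$ be the number of good forms in $\fB$ that lie in $\bigcup_{A<k\le2A}\cZ_\cS(k)$. Then, for every $j\geq1$,
\begin{equation}\label{T2}
\frac{\ell_\fB(j)}{j^3}\ll\frac{p^2}{A^2}\Big(z_\fB+r_\fB+\frac{t_\fB}{j}\Big)+\frac{h(\bM_\fB)\log A}{j},
\end{equation}
where $r_\fB,t_\fB\ge0$ satisfy $\sum r_\fB\le\psi(M)A$ and $\sum t_\fB\le v_p(\tau_\cS(A,M))$.

If $\cS=\{1\}$ and $p\equiv1\pmod{8M}$, then \eqref{T2} also holds with $\tau_{\{p\}}$ in place of $\tau_\cS$, and with numbers $z_\fB\geq0$ whose sum is at most $\sum_{A<k\le2A}\#\cZ_{\{p\}}(k)$.
\end{prop}
\begin{proof}
The $\phi_f$ with $f\in\cT_\fB$ give non-zero functionals on $\Hom(P,\cX_\fB)\otimes_RP_U(\Theta)$. Their systems of Hecke eigenvalues are distinct, so they are linearly independent. Proposition \ref{lower} gives \eqref{T1}.

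Put $\cX=\bigoplus\cX_\fB$. By Lemma \ref{Phi}, $\Phi(\cX)$ embeds in $\bigoplus_f\Phi(P_f)$. So Proposition \ref{key} shows that $e_D$ maps to zero in $\Phi(\cX)$ for every $D\in\cS$.

Let $k$ be any weight with $(-1)^{k/2}=\epsilon$. The map $\mu\mapsto\mu\otimes z^\nu$ is $T_0$-invariant. Hence $e_{D,k}$ lies in the kernel of the surjection
\[
\bH_k(M)\otimes\cO\to\cX(V_k).
\]
This kernel is stable under $T_n$ for $(n,Mp)=1$. It is also stable under $T_p$, which acts on any $\cX(V_k)$ by $\mu\otimes v\mapsto\sum_\alpha\mu\alpha^{-1}\otimes p^\nu\alpha v$, the sum being over the usual representatives of determinant $p$. By the properties of $\pr_f$, the surjection therefore factors through $\mathbf C_\cS(k)\otimes\cO$.

Let $\bH'\subset\bH_k(M)\otimes\cO$ be the common kernel of the Eisenstein eigenfunctionals and of the $\phi_f$ with $f\in\cZ_\cS(k)$. It is the sum of its block components. By Lemma \ref{height}, its image in $\cX(V_k)$ has length at most $v_p(\#\mathbf C_\cS(k)_{\rm tors})$. The quotient by $\bH'$ is free, and its Eisenstein part has rank at most $\psi(M)$. Taking $\fB$-components, we get
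\[
\len(\cX_\fB(V_k)/p^j)\le j\,(z_{\fB,k}+r_{\fB,k})+t_{\fB,k}.
\]
Here $z_{\fB,k}$ counts the members of $\cZ_\cS(k)$ in $\fB$, $r_{\fB,k}$ is the Eisenstein rank in $\fB$, and $t_{\fB,k}$ is the length of the image of $\bH'$ in $\cX_\fB(V_k)$. Insert this in Proposition \ref{upper} and sum over the regular $k\in(A,2A]$ with $(-1)^{k/2}=\epsilon$. Lemma \ref{alg}(3) then gives \eqref{T2}.

For the last assertion, use $V=V_k\otimes(\frac{\det}p)$. We still have $\bM(V)=\bH_k(M)\otimes\cO$. The Hecke operators change only by signs, and $\iota,W$ are unchanged because $\chi_p(-1)=\chi_p(M)=1$. The map
\[
\cX\to\cX(V),\qquad\mu\mapsto\sum_{a\bmod p}\chi_p(a)\ \mu\,n(-a/p)\otimes(pz-a)^\nu
\]
is $T_0$-invariant. Since $n(a/p)\in\widetilde\Gamma$, it sends the image of $e_1$ to that of $e_{p,k}$. So $\cX(V)$ is a quotient of $\mathbf C_{\{p\}}(k)\otimes\cO$, and the rest of the proof is the same.
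\end{proof}

\begin{cor}\label{remove}
Let $p\nmid M$, $K\ge p$ and $A\ge C_0p$. Then
\begin{equation}\label{R1}
\beta(K,Mp)\ll\beta(2A,M)+\frac1p+\frac{p\log A}K+\frac{p\,v_p(\tau_{\{1\}}(A,M))}{\psi(M)A^2K}.
\end{equation}
If $p\equiv1\pmod{8M}$, then also
\begin{equation}\label{R2}
\beta(K,M)\ll\frac{1}{\psi(M)A^2}\sum_{k\le2A}\#\cZ_{\{p\}}(k)+\frac1p+\frac{pA\log(AM)}K .
\end{equation}
\end{cor}
\begin{proof}
Discard the forms that are not good at $p$, using Lemma \ref{good}. Sort the remaining vanishing forms by $\epsilon_f$ and by block. Combine \eqref{T1} with \eqref{T2} at $j=j_0$, and sum over blocks using \eqref{size}. For \eqref{R1} take $U=I$. For \eqref{R2} take $U=G_0$, and use the last assertion of Proposition \ref{transfer} together with \eqref{tau}.
\end{proof}

\section{Uniform Non-vanishing for Small Levels}\label{s6}

\subsection{Common Vanishing of Many Twists}
The next lemma uses truncated Euler products in the manner of \cite{RS15}.

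\begin{lemma}\label{sieve}
Let $Y$ be large, $M\le Y^{1/1000}$ and $A=\exp(5\log^2Y)$. Let $\cS$ be a set of at least $Y^{9/10}$ primes $D\le Y$, all congruent to $1$ modulo $8M$. Then
\[
\sum_{A<k\le2A}\#\cZ_\cS(k)\ll A^2Y^{-1/5}.
\]
\end{lemma}
\begin{proof}
Let $f$ run over $\bigcup_{A<k\le2A}\cF^+(k,M)$, and let $\mathbb E$ denote the average over $D\in\cS$. The spectral large sieve \cite[Theorem 2]{DI82}, with the bound $L(1,\mathrm{Ad}f)\ll(\log A)^C$, gives
\begin{equation}\label{LS}
\sum_f\Big|\sum_{n\le A^{3/2}}c_n\lambda_f(n)\Big|^2\ll A^2Y^{0.01}\sum_n|c_n|^2 .
\end{equation}
For any bounded coefficients $a_D$, we also have
\begin{equation}\label{QLS}
\sum_{Y<n\le A^{3/2}}\frac{|\mathbb E\,a_D\chi_D(n)|^2}{n}\ll Y^{-0.39}.
\end{equation}
Indeed, a dyadic range $n\asymp B\le Y^3$ contributes $O_\varepsilon(Y^\varepsilon(1+Y/\sqrt B)/\#\cS)$ by the quadratic large sieve \cite[Theorem 1]{HB95}, after square factors are removed from $n$. A larger dyadic range contributes $O(1/\#\cS)$ by the P\'olya--Vinogradov inequality.

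Put $J=\lceil\log Y\rceil$ and
\[
\mathcal E_D(f)=\sum_{P^+(n)\le Y,\ \Omega(n)\le2J}\frac{\lambda_f(n)\chi_D(n)}{\sqrt n}.
\]
This sum contains every $n\le Y$ and no $n>A^{1/2}$. Each twist $f\otimes\chi_D$ has root number $+1$, so
\[
\tfrac12L(1/2,f\otimes\chi_D)=\sum_n\frac{\lambda_f(n)\chi_D(n)}{\sqrt n}\cdot\frac1{2\pi i}\int_{(1)}\frac{\Gamma(k/2+u)}{\Gamma(k/2)}\Big(\frac{D\sqrt M}{2\pi n}\Big)^ue^{u^2}\frac{du}u .
\]
The weight is $1+O(A^{-10})$ for $n\le A^{1/2}$, and the terms with $n>A^{3/2}$ are negligible. In the remaining range, move the contour to $\mathrm{Re}\,u=1/\log A$, which separates $k$ from $n$. Then \eqref{LS} and \eqref{QLS} give
\begin{equation}\label{approx}
\sum_f\big|\mathbb E\big(\tfrac12L(1/2,f\otimes\chi_D)-\mathcal E_D(f)\big)\big|^2\ll A^2Y^{-0.37}.
\end{equation}

Next put $\mathcal P_D(f)=\sum_q\lambda_f(q)\chi_D(q)q^{-1/2}$, over primes $q\le Y$ not dividing $M$. Expand $\mathcal P_D(f)^J=\sum c_n\lambda_f(n)$ by the Hecke relations. Then $\sum|c_n|^2$ is the $2J$-th moment of the same sum with independent Sato--Tate variables, so it is at most $(CJ\log\log Y)^J$. By \eqref{LS}, all but $O(A^2/Y)$ forms $f$ satisfy $|\mathcal P_D(f)|\le J/20$ for every $D\in\cS$.

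Take such an $f$, and put
\[
F(u)=\prod_{q\le Y}\sum_{i\ge0}\lambda_f(q^i)\chi_D(q)^iq^{-i/2}u^i .
\]
For $|u|\le1.4$, we have $\log F(u)=u\mathcal P_D(f)+O(\log\log Y)$. Hence $F(1)\ge Y^{-0.06}$. Now $\mathcal E_D(f)$ is the Taylor polynomial of $F$ of degree $2J$, evaluated at $1$. By Cauchy's estimate on $|u|=1.4$, it differs from $F(1)$ by $O(Y^{-1/2})$. Thus $\mathbb E\,\mathcal E_D(f)\gg Y^{-0.06}$, and the lemma follows from \eqref{approx}.
\end{proof}

\subsection{Proof of Theorem \ref{C}(1)}
Let $C_1\ge1000$ be a large absolute constant, and let $c_0$ be small in terms of $C_1$. For large $K$, put
\[
Z=\exp(2c_0\sqrt{\log K}),\qquad Y=Z^{C_1}.
\]
Let $M\le Z^{1/2}$, and suppose for a contradiction that $\beta(K,M)\ge Z^{-1/2}$.

Fix a prime $p\in(Z,2Z]$. Let $\mathcal D$ be the set of primes $D\le Y$ congruent to $1$ modulo $8Mp$. By the quantitative form of Linnik's theorem \cite[Corollary 18.8]{IK04}, $\#\mathcal D\ge YZ^{-3}$. For $\cS\subset\mathcal D$, let $B_\cS(A)$ be the set of forms in $\bigcup_{k\le2A}\cZ_\cS(k)$ that are good at $p$. Call $\cS$ \emph{$A$-rich} if $\#B_\cS(A)\ge A^2Z^{-6}$.

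\subsubsection{Each twist is rich}
Put $A_0=K/Y^3$. Apply \eqref{R2} at the prime $D\in\mathcal D$, with $A=A_0$. It gives $\sum_{k\le2A_0}\#\cZ_{\{D\}}(k)\gg\psi(M)A_0^2Z^{-1/2}$. By Lemma \ref{good}, only $O(\psi(M)A_0^2/Z)$ of these forms fail to be good at $p$. So $\{D\}$ is $A_0$-rich.

\subsubsection{Restoring the density}\label{restore}
Suppose that $\#B_\cS(A)\ge A^2Z^{-15}$, where $A\le K$, and let $Z^{10}\le A'\le AZ^{-40}$. We claim that $B_\cS(A')$ contains at least $A'^2Z^{-6}$ forms of weight in $(A',2A']$.

By \eqref{size}, there are $O(Z^3)$ blocks, and each has $h(\bM_\fB)\ll Z^3$. So one block and one sign account for $\gg A^2Z^{-18}$ members of $B_\cS(A)$. Take these as $\cT_\fB$. By \eqref{T1}, we have $\ell_\fB(j_0)\gg j_0^3Z^{-16}$, with $j_0\asymp A/Z$.

Lemma \ref{gap} now applies with $i=\lfloor j_0Z^{-23}\rfloor$, and gives $\ell_\fB(2i)\gg i^3Z^{-3}$. Use \eqref{T2} with $j=2i$ and with $A'$ in place of $A$. By \eqref{tau}, all its terms except the one containing $z_\fB$ are $O(Z^{-7})$. Hence $z_\fB\gg A'^2Z^{-5}$, which proves the claim.

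\subsubsection{Merging rich sets}
There are $O(ZA^2)$ newforms of level $M$ and weight at most $2A$. By Cauchy's inequality, any collection of at least $Z^8$ sets that are $A$-rich contains two members $\cS,\cS'$ with
\[
\#B_{\cS\cup\cS'}(A)=\#\big(B_\cS(A)\cap B_{\cS'}(A)\big)\ge A^2Z^{-15}.
\]
By \S\ref{restore}, the union $\cS\cup\cS'$ is $AZ^{-40}$-rich.

Start with the singletons in $\mathcal D$. As long as at least $Z^9$ sets remain, pair off all but at most $Z^8$ of them in this way. Replace each pair by its union, and discard the unpaired sets. A round divides $A$ by $Z^{40}$ and loses at most a proportion $1/Z$ of the remaining primes. There are at most $\log_2Y$ rounds. We end with an $A$-rich set $\cS$ satisfying
\[
\#\cS\ge\frac{\#\mathcal D}{2Z^9}\ge Y^{9/10},\qquad A\ge A_0Z^{-40\log_2Y}\ge Z^{40}\exp(5\log^2Y).
\]
The last inequality holds because $c_0$ is small.

Apply \S\ref{restore} once more, with $A'=\exp(5\log^2Y)$. It gives at least $A'^2Z^{-6}$ forms in $\bigcup_{A'<k\le2A'}\cZ_\cS(k)$. This contradicts Lemma \ref{sieve}. Hence $\beta(K,M)<Z^{-1/2}$. \qed

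\section{Uniform Non-vanishing in Weight and Level}\label{s7}

\subsection{Proof of Theorem \ref{C}(2)}
For bounded $q$, use Theorem \ref{C}(1). For large $q$, take $M=1$, $p=q$ and $A=C_0q$ in \eqref{R1}. By \eqref{tau}, $v_q(\tau_{\{1\}}(A,1))\ll q^3$. Hence
\[
\beta(K,q)\ll\beta(2C_0q,1)+\frac1q+\frac{q^2}K .
\]
The first term tends to zero as $q\to\infty$, by Theorem \ref{C}(1). \qed

\subsection{Proof of Theorem \ref{A}}
Put $\cL=\log X$ and $y=\exp(\cL^{1/5})$. Write $N=M_0p_1\cdots p_r$, where $M_0$ is the $y$-smooth part of $N$ and the $p_i$ are primes. Put $M_i=M_0p_1\cdots p_i$. By Rankin's trick, all but $O(X\exp(-\cL^{1/10}))$ integers $N\le X$ satisfy
\[
M_0\le\exp(\cL^{1/3}),\qquad r\le\cL^{1/10},\qquad p_1,\dots,p_r\ \text{distinct}.
\]

For $M\le X$, call a prime $p$ \emph{exceptional for $M$} if
\[
p\,v_p(\tau_{\{1\}}(A,M))>y\,\psi(M)A^3
\]
for some power of two $A$ with $2\le A\le X^4$. The integer $\tau_{\{1\}}(A,M)$ does not depend on $p$. So \eqref{tau} shows that $\sum1/p\ll\cL^2/y$, where the sum is over the primes exceptional for $M$. Summing over $M$, only $O(X\cL^3/y)$ integers $N\le X$ have a divisor $Mp$ with $p$ exceptional for $M$. We discard these as well.

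Let $K\ge P^+(N)\exp(\cL^{4/5})$. We may assume that $K$ is a power of two. Put $K_r=K$, and define $K_{r-1},\dots,K_0$ as follows.
\begin{itemize}
\item If $K\le X^4$, put $K_{i-1}=K_i/\Lambda$, where $\Lambda$ is the power of two in $[y^2,2y^2)$.
\item If $K>X^4$, put $K_{i-1}=K_i/(p_iy\log K)$.
\end{itemize}
In both cases $K_0\ge P^+(N)\exp(\cL^{3/4})$.

Apply \eqref{R1} with $(K,A,M,p)$ replaced by $(K_i,K_{i-1}/2,M_{i-1},p_i)$. Its last term is $O(1/y)$. In the first case this holds because $p_i$ is not exceptional for $M_{i-1}$, and in the second it follows from \eqref{tau}. The other error terms are also $O(1/y)$. Thus
\[
\beta(K_i,M_i)\le C\big(\beta(K_{i-1},M_{i-1})+1/y\big).
\]
Theorem \ref{C}(1) applies to $(K_0,M_0)$, and gives $\beta(K_0,M_0)\ll\exp(-c_0\cL^{3/8})\ll1/y$. Therefore
\[
\beta(K,N)\ll(2C)^r/y\ll\exp(-\cL^{1/10}).
\]
This proves the theorem. \qed

\subsection{Proof of Corollary \ref{B}}
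We have $\#\cF(k,N)\ll k\varphi(N)$, and $\sum_{k\le K}\#\cF(k,N)\gg\varphi(N)K^2$ for large $K$ \cite{GM05}. Moreover, $\#\cF^+(k,N)=\frac12\#\cF(k,N)+O(N^{2/3})$ \cite{KM23}, and $\psi(N)/\varphi(N)\ll(\log\log N)^2$ for large $N$.

The denominator in \eqref{box} has order $X^2K^2$. The levels with $P^+(N)>X\exp(-\cL^{4/5})$ number $O(X\cL^{-1/5})$. Together with the exceptional levels of Theorem \ref{A}, they contribute $O(X^2K^2\cL^{-1/5})$ forms. Theorem \ref{A} applies to all other levels, and \eqref{box} follows.

For the second assertion, apply Theorem \ref{A} on dyadic ranges of $N$, with $K=N^\alpha$. The integers with $P^+(N)\le N^\alpha\exp(-(\log2N)^{4/5})$ have density $\rho(1/\alpha)$. \qed

\end{document}
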